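\documentclass{memo-l}

\usepackage{amssymb}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\newcommand{\BP}[1]{BP\langle #1\rangle}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\longto}{\longrightarrow}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

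\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\begin{document}

\frontmatter

\title[The Tate construction on $\BP{n}$]{A Splitting of the Tate Construction \\ on Truncated Brown--Peterson Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a prime $p$ and an integer $n\ge1$, we prove that the $C_p$-Tate construction on $\BP{n}$ is equivalent to the product of all even suspensions of the $p$-completion of $\BP{n-1}$. This was conjectured in 1986 by Davis, Johnson, Klippenstein, Mahowald and Wegmann, who proved the case $n=2$. More generally, for an elementary abelian $p$-group of rank $r\le n$, the geometric fixed points of Borel equivariant $\BP{n}$ split, after $H\bF_p$-localisation, into suspensions of $\BP{n-r}$. The proof combines an estimate for quotients of formal group laws with a vanishing line for the odd classes in the Adams spectral sequence for self-maps of $\BP{m}$.
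\end{abstract}

\maketitle

\tableofcontents

\mainmatter

\chapter{Introduction}

The Tate spectral sequence, which Hedenlund and Rognes~\cite{HR24} have set up with its products for a wide class of compact Lie groups, is the basic tool for computing the homotopy groups of a Tate construction. This paper takes up the question that remains when such a computation is finished: which spectrum has been computed? We answer it for the truncated Brown--Peterson spectra, where the homotopy groups have been known for forty years and the homotopy type has been conjectured for as long.

The question matters because Tate constructions change chromatic height. Applied to topological Hochschild homology they can raise it, as in~\cite{HW22}. Applied to a trivial action of a finite group they lower it, a phenomenon known as blueshift. The spectra $\BP{n}$ are the standard connective examples of each height, and the conjecture proved here is the most precise form that blueshift can take for them.

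\section*{Background and aim}

Fix a prime $p$. If $C_p$ acts trivially on a spectrum $X$, then
\[
X^{tC_p}=\bigl(\widetilde{EC_p}\wedge F(EC_{p+},X)\bigr)^{C_p}
\simeq \Sigma\holim_N\,(P_{-N}\wedge X)\,,
\]
where $P_{-N}$ is the stunted lens spectrum with bottom cell in dimension $-N$; see~\cite[\S16]{GM95}. For the sphere spectrum this limit is determined by the Segal conjecture; see~\cite{Lin80}, and~\cite{Nik26} for a recent proof at all primes. Davis and Mahowald~\cite{DM84} found that for connective $K$-theory it splits into integral Eilenberg--Mac Lane spectra. For general $n$ one has
\[
\pi_*\bigl(\BP{n}^{tC_p}\bigr)\cong \bZ_{(p)}[v_1,\dots,v_n]((t))/([p](t))\,,
\qquad |t|=-2\,.
\]
The relation can be solved for $v_n$, so these are the homotopy groups of a product of suspensions of $\BP{n-1}^\wedge_p$. Davis, Johnson, Klippenstein, Mahowald and Wegmann~\cite{DJKMW86} conjectured that the spectrum is such a product, and proved this for $n=2$.

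Weaker forms of blueshift have since been established in great generality, by Greenlees--Sadofsky~\cite{GS96}, Hovey--Sadofsky~\cite{HS96} and Kuhn~\cite{Kuh04}. Ando, Morava and Sadofsky~\cite{AMS98} proved a periodic and completed version of the splitting at all heights, and Bailey and Ricka~\cite{BR19} proved an analogue for $tmf$. To the best of our knowledge, the conjecture itself has remained open for every $n\ge3$.

The difficulty is the following. The obstructions to splitting lie in the odd stems of the Adams spectral sequence for self-maps of $\BP{n-1}$. Angeltveit and Lind~\cite{AL17} showed that there are no obstructions in stem $-1$, and deduced that the $p$-completion of $\BP{n-1}$ is determined by its cohomology. But the Tate construction should contain a copy of $\BP{n-1}$ in every even degree, so that all odd stems are involved, and many of those contain non-zero classes. Our aim is to show that the obstructions which actually occur have too high an Adams filtration to be among them.

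\section*{Main results}

Our main result is the conjecture, which is proved as Theorem~\ref{thm:cyclic}.

\begin{theorem}
For every prime $p$ and every $n\ge1$ there is an equivalence of spectra
\[
\BP{n}^{tC_p}\simeq\prod_{i\in\bZ}\Sigma^{2i}\BP{n-1}^\wedge_p\,.
\]
\end{theorem}

We do not claim that this equivalence respects products or $MU$-module structures. The method also applies to groups of higher rank. For $V=(C_p)^r$, let $\Phi^V\BP{n}$ be the geometric fixed points of $F(EV_+,\BP{n})$. When $r=1$ this is the Tate construction. The following appears below as Theorem~\ref{thm:rank}.

\begin{theorem}
Let $1\le r\le n$. After $H\bF_p$-localisation, $\Phi^V\BP{n}$ is equivalent to a wedge of even suspensions of $\BP{n-r}$.
\end{theorem}

\subsection*{A vanishing line}

The algebraic input, proved as Theorem~\ref{thm:vanishing}, locates the odd classes. Here $\cA_*$ is the dual Steenrod algebra and $H_*$ is mod~$p$ homology.

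\begin{theorem}
For all $p$ and $m\ge0$, if $d$ is odd and $d+2s>0$, then
\[
\Ext_{\cA_*}^{s,d+s}(H_*\BP{m},H_*\BP{m})=0\,.
\]
\end{theorem}

This extends the vanishing result of~\cite{AL17}. A vanishing line for the same classes was obtained by Lee~\cite{Lee24}, for odd $p$ and for $p=2$ with $m\le3$. We need the particular line above, at all primes. We prove it by identifying the groups with the cohomology of vector bundles on a weighted projective space, and showing that these bundles are positive in a sense close to Castelnuovo--Mumford regularity.

\subsection*{A splitting criterion}

Give $v_i$ the \emph{weight} $p^i$, where $v_0=p$. The weight of a monomial is thus half of its degree plus its number of factors. The vanishing line leads to a criterion for splitting that only involves the formal group law. It is proved as Theorem~\ref{thm:splitting}.

\begin{theorem}
Let $E$ be an $MU$-ring spectrum with even, commutative homotopy ring and $p$-typical formal group law. Suppose that $v_0,\dots,v_m$ is a regular sequence in $E_*$, and that each $v_j$ with $j>m$ is an $E_*$-linear combination of monomials in $v_0,\dots,v_m$ of weight at least $p^j$. After $H\bF_p$-localisation, $E$ is equivalent to a wedge of even suspensions of $\BP{m}$.
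\end{theorem}

The proof is an obstruction argument in synthetic spectra. The idea of using them to place obstructions above a vanishing line goes back to Burklund~\cite{Bur22}.

\subsection*{The Tate construction}

The usual orientation of $\BP{n}^{tC_p}$ does not satisfy the criterion. However, the class $t$ is an invertible point of order $p$ on the formal group, so the quotient isogeny of Quillen~\cite{Qui71} and Ando~\cite{And95} provides a second orientation. We show that passing to this quotient multiplies weights by $p$, which is what the criterion requires.

\section*{Organisation}

\begin{description}
\item[Chapter 2] We prove the vanishing line. This chapter is purely algebraic.
\item[Chapter 3] We prove the splitting criterion. From Chapter 2 we only use Theorem~\ref{thm:vanishing}.
\item[Chapter 4] We verify the criterion for $\Phi^V\BP{n}$. The case of the cyclic group is completed in Section~\ref{sec:summary}.
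\end{description}

Throughout, spectra are $p$-local and $H=H\bF_p$. Quillen's splitting gives $MU_*=BP_*[y_i: i\ne p^j-1]$, with the $y_i$ in the kernel of the retraction $MU_*\to BP_*$. We let $v_j\in BP_*$ be the Araki generators, and put
\[
\BP{m}=MU/(y_i,\ v_j: j>m)\,.
\]
By~\cite{AL17}, other generators give the same spectrum after $p$-completion. We refer to~\cite[Appendix~A2]{Rav86} for standard facts about formal group laws.

\chapter{A Vanishing Line for Odd Classes}

In this chapter we fix $m\ge0$ and write $B=\BP{m}$. In Section~2.1 we describe the Adams $E_2$-page for self-maps of $B$ by a Koszul complex. In Section~2.2 we show that, away from the origin, this complex is built from positive vector bundles. The vanishing line follows in Section~2.3.

\section{The Koszul complex}

The comodule $H_*B$ is coinduced from the trivial comodule over the dual of the exterior algebra $\Lambda(Q_0,\dots,Q_m)$; see~\cite{Wil75}. It has a basis of monomials in conjugate Milnor generators $\xi_1,\xi_2,\dots$ and $\tau_{m+1},\tau_{m+2},\dots$ that are square-free in the~$\tau_j$. Here $|\xi_a|=2p^a-2$ and $|\tau_j|=2p^j-1$. For $p=2$ these symbols stand for $\zeta_a^2$ and $\zeta_{j+1}$. The $Q_i$ act as derivations, with $Q_i\xi_a=0$ and, up to a common sign, $Q_i\tau_j=\xi_{j-i}^{p^i}$.

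\begin{definition}
Let $S=\bF_p[v_0,\dots,v_m]$, and let $K$ be the Koszul complex
\[
K=S[\xi_1,\xi_2,\dots]\otimes\Lambda(\tau_{m+1},\tau_{m+2},\dots)\,,
\qquad
\partial\tau_j=f_j=\sum_{i=0}^m v_i\,\xi_{j-i}^{p^i}\,.
\]
The differential preserves two gradings. For the \emph{weight}, the generators $v_i$, $\xi_a$ and $\tau_j$ have degrees $p^i$, $p^a-1$ and $p^j$. For the second grading they have degrees $0$, $p^a$ and $p^j$, and we write $K=\bigoplus_\beta K_\beta$ for the resulting decomposition. Each $K_\beta$ is a bounded complex of finitely generated free $S$-modules. Let $C_\beta=\Hom_S(K_\beta,S)$, a cochain complex graded by weight.
\end{definition}

\begin{lemma}\label{lem:koszul}
The group $\Ext^{s,d+s}_{\cA_*}(H_*B,H_*B)$ embeds in the direct sum of the weight $w$ parts of the groups $H^c(C_\beta)$, taken over all $\beta$ and all $(c,w)$ with $2w+c=d+2s$.
\end{lemma}

\begin{proof}
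By change of rings, these $\Ext$-groups are those of the $\Lambda(Q_0,\dots,Q_m)$-module $H_*B$ with coefficients in $\bF_p$. The Koszul resolution computes them as the cohomology of $\Hom(H_*B,S)$ with differential $\sum v_iQ_i$. In each bidegree this complex is finite-dimensional, and it agrees there with $\bigoplus_\beta C_\beta$. Consider the product of a monomial in $S$ having $s$ factors with the dual of a monomial containing $c$ of the~$\tau_j$. If it has weight $w$, then it lies in Adams filtration $s$ and in stem $2w-2s+c$.
\end{proof}

\section{Positive vector bundles}

Let $U=\Spec S\smallsetminus\{0\}$ and $\sigma=1+p+\dots+p^m$. All sheaves on $U$ will be graded by weight, that is, equivariant for the corresponding action of the multiplicative group. We write $\cO(u)$ for the free sheaf on a generator of weight $-u$. For a vector bundle $\cE$, let $T(\cE)=\bigoplus_eT^e(\cE)$ be the quotient of $\Sym(\cE)$ by the $p$th powers of the local sections of $\cE$. Each $T^e(\cE)$ is again a vector bundle.

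\begin{definition}
A vector bundle $\cE$ on $U$ is \emph{positive} if there is an exact sequence
\[
\cdots\longto L_1\longto L_0\longto\cE\longto0
\]
in which each $L_i$ is a finite sum of sheaves $\cO(u)$ with $u\ge0$.
\end{definition}

\begin{lemma}\label{lem:positive}
Let $\cE$ and $\cE'$ be positive.
\begin{enumerate}
\item The bundles $\cE\otimes\cE'$ and $T^e(\cE^\vee)^\vee$ are positive.
\item For $c\ge1$, the group $H^c(U,\cE)$ is concentrated in weights $\le-\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the tensor product, take the tensor product of two resolutions. Next, let $L_\bullet\to\cE$ correspond to a resolution of $\cE$ under the Dold--Kan correspondence. Its terms are again finite sums of sheaves $\cO(u)$ with $u\ge0$. On each affine open subset it is a simplicial homotopy equivalence, so it remains a resolution after any functor is applied termwise~\cite{DP61}. The functor $T^e((-)^\vee)^\vee$ takes a sum of line bundles to a sum of tensor products of those line bundles. This proves~(1).

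The higher cohomology of $\cO$ on $U$ is spanned by the Laurent monomials in which every $v_i$ has negative exponent, so (2) holds for each $L_i$. In weights $>-\sigma$ it follows that $H^c(U,\cE)$ injects into $H^{c+1}$ of the kernel of $L_0\to\cE$, and this kernel is again positive. Since $U$ has cohomological dimension $m$, iteration proves~(2).
\end{proof}

\begin{definition}
For $k\ge1$, let $\cL_k$ be the sheaf on $U$ with generators $\xi_a^{p^{k-a}}$, for $1\le a\le k$, and with the linear relations
\[
f_j^{p^{k-j}}=\sum_{i=0}^m v_i^{p^{k-j}}\,\xi_{j-i}^{p^{k-j+i}}=0\,,\qquad m<j\le k\,.
\]
\end{definition}

\begin{lemma}\label{lem:BR}
The sheaf $\cL_k$ is a vector bundle of rank $\min(k,m)$, and $\cL_k^\vee$ is positive.
\end{lemma}

\begin{proof}
At a point of $U$, let $i$ be the least index with $v_i\ne0$. The last generator occurring in the $j$th relation is then the power of $\xi_{j-i}$. So the relations are linearly independent at every point, which gives the first claim.

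Put $\cF=\bigoplus_{a=1}^k\cO(p^k-p^{k-a})$. If $k\le m$, then $\cL_k^\vee=\cF$ is positive. Otherwise put $g=k-m$. Then $\cL_k^\vee$ is the kernel of a surjection from $\cF$ to $\cG=\cO(p^k)^{\oplus g}$. The Buchsbaum--Rim complex of a surjection of vector bundles is exact~\cite[Section~A2.6]{Eis95}. It resolves the kernel on the left by the bundles
\[
\Lambda^{g+1+i}\cF\otimes(\Sym^i\cG)^\vee\otimes\Lambda^g\cG^\vee\,,\qquad 0\le i<m\,.
\]
Each of these is a sum of sheaves $\cO(u)$ with
\[
u\ \ge\ (g+1+i)p^k-\sum_{a=1}^kp^{k-a}-(g+i)p^k\ =\ p^k-\frac{p^k-1}{p-1}\ >\ 0\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:PBW}
On $U$, the complex $K_\beta$ is a resolution of a vector bundle $\cK_\beta$. This bundle has a finite filtration whose quotients are direct sums of bundles of the form $\bigotimes_kT^{e_k}(\cL_k)$.
\end{lemma}

\begin{proof}
At a point of $U$, with $i$ as in the previous proof, $f_j$ is a unit times a monic polynomial in $\xi_{j-i}$ whose coefficients involve only earlier variables. Hence the $f_j$ form a regular sequence on each fibre. A bounded complex of vector bundles whose fibres have homology only in degree $0$ resolves a vector bundle. This gives $\cK_\beta$, and an Euler characteristic count gives
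\[
\sum_\beta\operatorname{rank}(\cK_\beta)\,z^\beta
=\frac{\prod_{j>m}(1-z^{p^j})}{\prod_{a\ge1}(1-z^{p^a})}
=\prod_{a=1}^m\frac1{1-z^{p^a}}\,.
\]

The algebra $\cK=\bigoplus_\beta\cK_\beta=\cO[\xi_1,\xi_2,\dots]/(f_j)$ is generated by the images of the evident maps $\cL_k\to\cK_{p^k}$. Filter it by the number of factors taken from these images. The $p$th power of a section of $\cL_k$ lies in the image of $\cL_{k+1}$, so we obtain a surjection
\[
\bigotimes_{k\ge1}T(\cL_k)\longto\gr\cK\,.
\]
The ranks of the source have generating function
\[
\prod_{k\ge1}\left(\frac{1-z^{p^{k+1}}}{1-z^{p^k}}\right)^{\min(k,m)}
=\prod_{k=1}^m\frac1{1-z^{p^k}}\,.
\]
For each $\beta$ the kernel is therefore a subsheaf of generic rank $0$ in a vector bundle on an integral scheme, and so it vanishes.
\end{proof}

\section{The vanishing line}

\begin{theorem}\label{thm:vanishing}
For $c\ge1$, the group $H^c(C_\beta)$ is concentrated in weights $\le-c$. Consequently, $\Ext^{s,d+s}_{\cA_*}(H_*B,H_*B)=0$ whenever $d$ is odd and $d+2s>0$.
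\end{theorem}

\begin{proof}
Let $\mathfrak m=(v_0,\dots,v_m)$. By Lemma~\ref{lem:PBW}, the restriction of $C_\beta$ to $U$ is quasi-isomorphic to $\cK_\beta^\vee$. So there is an exact sequence
\[
H^c\bigl(R\Gamma_{\mathfrak m}C_\beta\bigr)\longto H^c(C_\beta)\longto H^c(U,\cK_\beta^\vee)\,.
\]
Note that $\sigma\ge m+1$. The right hand group vanishes for $c>m$. For $1\le c\le m$ it lies in weights $\le-\sigma\le-c$, by Lemmas~\ref{lem:positive}, \ref{lem:BR} and~\ref{lem:PBW}.

The local cohomology of $S$ lies in cohomological degree $m+1$ and in weights $\le-\sigma$. The left hand group is therefore a subquotient of $H^{m+1}_{\mathfrak m}(C_\beta^{c-m-1})$. Since $C_\beta^b$ is free on generators of weight $\le-b$, it lies in weights $\le-\sigma-(c-m-1)\le-c$. This proves the first claim.

If $d$ is odd, then only odd $c$ contribute in Lemma~\ref{lem:koszul}. A non-zero contribution has $d+2s=2w+c\le-c<0$.
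\end{proof}

\chapter{A Splitting Criterion}

In this chapter we keep $B=\BP{m}$ and write $I=(v_0,\dots,v_m)$. Section~3.1 introduces the ring spectra to which the criterion applies, and Section~3.2 recalls what we need about synthetic spectra. In Section~3.3 we construct a map out of $B$ by means of a universal example. In Section~3.4 we show that any such map gives a splitting.

\section{Admissible ring spectra}

An \emph{$MU$-ring spectrum} is an $MU$-module $E$ with module maps $MU\to E$ and $E\wedge_{MU}E\to E$ satisfying the two unit laws up to homotopy. Quotients of $MU$ by regular sequences are examples; see~\cite[Chapter~V]{EKMM97} and~\cite{Str99}.

Suppose that $N_1,N_2,\dots$ are $MU$-modules under $MU$, each with a unital module map to $E$. Multiplying these maps and passing to the colimit along the units gives a unital map from the infinite smash product of the $N_i$ over $MU$ to $E$. In particular, if elements $z_1,z_2,\dots$ of $MU_*$ vanish in $E_*$, then the unit of $E$ extends over $MU/(z_1,z_2,\dots)$.

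For an $MU$-module $X$ we put
\[
X/I^{[a]}=X\wedge_{MU}MU/(v_0^a,\dots,v_m^a)\,,\qquad
X/I=X/I^{[1]}\,,\qquad
\widehat X=\holim_aX/I^{[a]}\,.
\]
If $v_0,\dots,v_m$ is regular on $X_*$, then $\widehat X_*$ is the $I$-adic completion of $X_*$. The map $X\to\widehat X$ always becomes an equivalence modulo $I$. It is therefore an $H$-equivalence: each $v_i$ acts as zero on the homology of any $MU$-module $N$, so that $H_*N$ injects into $H_*(N/I)$.

\begin{definition}\label{def:admissible}
An $MU$-ring spectrum $E$ is \emph{$m$-admissible} if the following hold.
\begin{enumerate}
\item $E_*$ is a commutative ring concentrated in even degrees, in which the $y_i$ vanish and $v_0,\dots,v_m$ is a regular sequence.
\item For each $j>m$, the element $v_j\in E_*$ lies in the ideal generated by the monomials in $v_0,\dots,v_m$ of weight at least $p^j$.
\end{enumerate}
\end{definition}

In (2) it is enough to use monomials of weight exactly $p^j$. Indeed, if the factors of a monomial are listed by decreasing weight, then the partial sums of the weights cannot skip $p^j$.

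\begin{lemma}\label{lem:nilpotent}
If $E$ is $m$-admissible, then $E/I$ is a retract of $H\wedge E/I$. Hence each $E/I^{[a]}$ is $H$-nilpotent, and $\widehat E$ is the $H$-localisation of $E$.
\end{lemma}

\begin{proof}
The spectrum $E/I$ is an $MU$-ring spectrum in which all the $y_i$ and $v_j$ vanish. So its unit extends over $H$, and the product gives the retraction. Each $E/I^{[a]}$ is a finite extension of suspensions of $E/I$, and a limit of $H$-nilpotent spectra is $H$-local.
\end{proof}

\section{Synthetic spectra}

We use Pstr\k{a}gowski's stable, symmetric monoidal $\infty$-category of $H$-based synthetic spectra. The following facts are proved in~\cite[Section~4]{Pst23} and~\cite[Section~9 and Appendix~A]{BHS23}. We write $\lambda$ for the map that is called $\tau$ there.

\begin{enumerate}
\item[(a)] There is a fully faithful, symmetric monoidal functor $\nu$ from spectra to synthetic spectra. It preserves filtered colimits, and it preserves the cofibre sequences that induce short exact sequences in homology.
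\item[(b)] Put $\Sigma^{d,s}X=\Sigma^{-s}\nu(S^{d+s})\wedge X$, so that $\Sigma=\Sigma^{1,-1}$. There is a natural map $\lambda\colon\Sigma^{0,-1}X\to X$. Inverting it defines a symmetric monoidal, colimit-preserving functor to spectra, and $\lambda^{-1}\nu Y\simeq Y$.
\item[(c)] There is a $t$-structure, compatible with smash products, in which each $\nu Y$ is connective. The truncation $(\nu Y)_{<l}$ is $\nu Y/\lambda^l$, and $\nu Y/\lambda$ is the object of the heart that corresponds to the comodule $H_*Y$. For connective $X$ we have $\Map(X,\nu Y)\simeq\Map(\lambda^{-1}X,Y)$.
\item[(d)] There are isomorphisms $[\Sigma^{d,s}\nu X,\nu Y/\lambda]\cong\Ext^{s,d+s}_{\cA_*}(H_*X,H_*Y)$.
\item[(e)] If $Y$ is $H$-nilpotent complete, for instance if it is $H$-nilpotent, then $\nu Y\simeq\lim_l\nu Y/\lambda^l$.
\end{enumerate}

Since $v_j$ acts as zero in homology, $\nu$ preserves the cofibre sequence
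\[
MU\longto MU/v_j\longto\Sigma^{2p^j-1}MU\,.
\]
The connecting map defines a class $\tilde v_j$ in $\nu MU$ of bidegree $(2p^j-2,1)$. It becomes $v_j$ when $\lambda$ is inverted. For the same reason,
\begin{equation}\label{eq:cone}
(\nu MU/\tilde v_j)\wedge_{\nu MU}\nu N\simeq\nu(N/v_j)
\end{equation}
for every $MU$-module $N$.

\section{The universal example}

\begin{construction}
Let $j>m$. For each monomial $v^\alpha$ in $v_0,\dots,v_m$ of weight $p^j$, let $l(\alpha)+1$ be its number of factors. Introduce a variable $c_\alpha$ of bidegree $(2l(\alpha),-l(\alpha))$, and call $l(\alpha)$ its \emph{order}. Then $c_\alpha\tilde v^\alpha$ has the same bidegree as $\tilde v_j$. Note that
\begin{equation}\label{eq:order}
l(\alpha)\ge p^{j-m}-1\ge1\,.
\end{equation}

Let $L_j$ be the free $\nu MU$-module on the monomials $c$ in these variables. We give it the decreasing filtration in which $\Fil^l$ is spanned by the monomials of total order at least $l$. Let $Z_j$ be the cofibre of the filtered module map
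\[
\Sigma^{2p^j-2,1}L_j\longto L_j\,,\qquad
c\longmapsto\tilde v_j\,c-\sum_\alpha\tilde v^\alpha\,c_\alpha c\,.
\]
Finally, form the filtered synthetic spectrum
\[
Z=\nu BP\wedge_{\nu MU}Z_{m+1}\wedge_{\nu MU}Z_{m+2}\wedge_{\nu MU}\cdots
\]
by Day convolution, with $\nu BP$ in filtration $0$. The infinite product is the colimit along the unit maps. We also write $Z$ for $\Fil^0Z$.
\end{construction}

\begin{lemma}\label{lem:Z}
The object $\Fil^lZ$ is $l$-connective. We have $\gr^0Z\simeq\nu B$, and $\gr^lZ$ is a finite sum of copies of $\Sigma^{2l,-l}\nu B$.
\end{lemma}

\begin{proof}
A monomial of order $l$ generates an $l$-connective summand of $L_j$. Hence $\Fil^lZ_j$, being the cofibre of a map from an $(l-1)$-connective object to an $l$-connective one, is $l$-connective. This property passes to Day convolutions and to colimits.

By~\eqref{eq:order}, the map defining $Z_j$ induces multiplication by $\tilde v_j$ on associated graded objects. By~\eqref{eq:cone}, it follows that $\gr Z$ is a sum of shifts of $\nu B$, indexed by the monomials in all of the $c_\alpha$. By~\eqref{eq:order} again, only finitely many of these have a given order.
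\end{proof}

\begin{lemma}\label{lem:ZtoE}
If $E$ is $m$-admissible, then there is a unital map $Z\to\nu E$.
\end{lemma}

\begin{proof}
Since $Z$ is connective, fact (c) reduces us to finding a unital map $\lambda^{-1}Z\to E$. By the remarks in Section~3.1, it suffices to find unital module maps to $E$ from $BP$ and from each $\lambda^{-1}Z_j$. The first exists because the $y_i$ vanish in $E_*$. For the second, write $v_j=\sum_\alpha\gamma_\alpha v^\alpha$ in $E_*$. Map the free module $\lambda^{-1}L_j$ to $E$ by substituting $\gamma_\alpha$ for $c_\alpha$ in each monomial. This map kills the elements $v_jc-\sum v^\alpha c_\alpha c$, so it extends over $\lambda^{-1}Z_j$.
\end{proof}

\begin{proposition}\label{prop:phi}
If $E$ is $m$-admissible, then there is a map of spectra $\phi\colon B\to\widehat E$ with $\phi_*(1)\equiv1$ modulo $I$.
\end{proposition}

\begin{proof}
Consider the tower $X_l=(Z/\Fil^lZ)/\lambda^l$, for $l\ge1$. It begins with $X_1=\nu B/\lambda$. By Lemma~\ref{lem:Z}, the fibre of $X_{l+1}\to X_l$ is a finite extension of objects
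\[
Y=\Sigma^{2a,-a-b}\,\nu B/\lambda\,,\qquad a,b\ge0\,.
\]
By (d) we have
\[
[\nu B,\Sigma Y]\cong\Ext_{\cA_*}^{s,d+s}(H_*B,H_*B)\,,\qquad(d,s)=(-2a-1,\ a+b+1)\,.
\]
Here $d$ is odd and $d+2s=2b+1>0$, so this group vanishes by Theorem~\ref{thm:vanishing}. The projection $\nu B\to X_1$ therefore lifts, one stage at a time, to a map $\nu B\to\lim_lX_l$.

The fibre of $Z\to X_l$ is an extension of $\Fil^lZ$ and $\Sigma^{0,-l}(Z/\Fil^lZ)$, so it is $l$-connective. Together with Lemma~\ref{lem:ZtoE}, this gives a map of towers
\[
X_l\longto(X_l)_{<l}\simeq Z_{<l}\longto(\nu E)_{<l}\,.
\]
By Lemma~\ref{lem:nilpotent} and (e), we obtain a map
\[
\nu B\longto\lim_l\,(\nu E)_{<l}\longto\lim_a\lim_l\,\bigl(\nu(E/I^{[a]})\bigr)_{<l}\simeq\lim_a\nu(E/I^{[a]})\,.
\]
Since $\nu$ is fully faithful, this amounts to a map $\phi\colon B\to\widehat E$.

The effect in homology of the composite $B\to E/I$ is given by the case $l=1$ of the map of towers, so it preserves the unit. The Hurewicz map of $E/I$ is injective by Lemma~\ref{lem:nilpotent}. Hence $\phi_*(1)$ maps to $1$ in $\pi_*(E/I)=E_*/I$.
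\end{proof}

\section{The splitting}

\begin{theorem}\label{thm:splitting}
Let $E$ be $m$-admissible, and let $\{b\}\subset E_*$ be homogeneous elements that lift an $\bF_p$-basis of $E_*/I$. Put $W=\bigvee_b\Sigma^{|b|}B$. Then there is an equivalence of spectra $\widehat W\simeq\widehat E$. In particular, $W$ and $E$ have equivalent $H$-localisations.
\end{theorem}

\begin{proof}
Multiplication by $b$ is a module self-map of $E$, so it acts on $\widehat E$. The maps $b\cdot\phi$ define a map $W\to\widehat E$. Since $W\to\widehat W$ is an $H$-equivalence and $\widehat E$ is $H$-local, it extends to a map $f\colon\widehat W\to\widehat E$. We show that $f_*$ is bijective.

Given $z\in\widehat W_*$, the composite $MU\xrightarrow{z}\widehat W\xrightarrow{f}\widehat E$ extends to a left $MU$-module map $MU\wedge MU\to\widehat E$. Its effect $g$ on homotopy groups satisfies $f_*(az)=g(\eta_Ra)$ for all $a\in MU_*$. Recall that $\eta_Rv_i\equiv v_i$ modulo $(v_0,\dots,v_{i-1})$. For a monomial $v^\alpha$ in $v_0,\dots,v_m$ with $s$ factors, it follows that
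\begin{equation}\label{eq:triangular}
f_*(v^\alpha z)\in v^\alpha f_*(z)+\sum_{\alpha'}v^{\alpha'}\widehat E_*\,,
\end{equation}
where $v^{\alpha'}$ ranges over the monomials with $s$ factors and smaller weight.

In particular, $f_*$ preserves the $I$-adic filtrations. On both sides the filtration is complete, and its $s$th quotient is a finite sum of copies of $E_*/I$, indexed by the monomials with $s$ factors. On the zeroth quotient $f_*$ is the identity, by Proposition~\ref{prop:phi}. By~\eqref{eq:triangular}, on the $s$th quotient it is then triangular with identity maps on the diagonal. Hence $f_*$ is bijective.
\end{proof}

\chapter{The Tate Construction}

In this chapter we apply Theorem~\ref{thm:splitting}. In Section~4.1 we estimate the coefficients of the quotient of a formal group law by a point of order $p$. In Section~4.2 we use this to make the completion of $\Phi^V\BP{n}$ admissible. Section~\ref{sec:summary} treats the cyclic group.

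\section{Quotients of formal group laws}

Let $E_*$ be a commutative graded ring, concentrated in even degrees. Suppose that it is complete with respect to homogeneous ideals $E_*=J_0\supset J_1\supset\cdots$ that satisfy $J_aJ_b\subset J_{a+b}$.

\begin{definition}
A $p$-typical formal group law $F$, classified by a graded ring map $BP_*\to E_*$, has \emph{level} $w\ge1$ if $v_j$ maps into $J_{wp^j}$ for every $j\ge0$.
\end{definition}

A monomial of degree $2d>0$ has weight at least $d+1$. For a law of level $w$, it follows that
\begin{equation}\label{eq:degree}
BP_{2d}\ \text{ maps into }\ J_{w(d+1)}\qquad\text{for all }d>0\,.
\end{equation}
Hence $F$ is additive modulo $J_1$, and its coefficients tend to zero. Power series whose coefficients tend to zero can be evaluated on arbitrary elements of $E_{-2}$, compatibly with composition. We call $x_1,\dots,x_r\in E_{-2}$ \emph{independent points} if $[p](x_l)=0$ for each $l$, and if every non-trivial $\bF_p$-linear combination of them is a unit modulo~$J_1$.

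\begin{proposition}\label{prop:quotient}
If $F$ has level $w$ and admits $r\ge1$ independent points, then it is strictly isomorphic to a $p$-typical law of level $pw$ that admits $r-1$ independent points.
\end{proposition}

\begin{proof}
We begin with the universal case. Let $\langle p\rangle(t)=[p](t)/t$. Over the graded ring $\Lambda_*=BP_*[[t]]/(\langle p\rangle(t))$, the series
\[
q(X)=\prod_{i=0}^{p-1}\bigl(X+_F[i](t)\bigr)
\]
is a homomorphism from $F$ to a formal group law $F'$; see~\cite{Qui71} and~\cite{And95}. The classifying map $\psi\colon MU_*\to\Lambda_*$ of $F'$ multiplies degrees by $p$. Modulo $t$ we have $p=0$ and $q(X)=X^p$, so that $F'$ reduces to the Frobenius twist of $F$. For each $j\ge0$ we can therefore write
\[
\psi(v_j)=v_j^p+\sum_{l\ge1}z_lt^l\,,\qquad z_l\in BP_{2(p^{j+1}-p+l)}\,.
\]
Since $BP_*$ is concentrated in degrees divisible by $2(p-1)$, we have $z_l=0$ for $l<p-1$. Every non-zero $z_l$ thus has degree at least $2(p^{j+1}-1)$.

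Now put $x=x_1$, which is a unit. By~\eqref{eq:degree}, the substitution $t\mapsto x$ defines a ring map $\Lambda_*\to E_*$, and
\begin{equation}\label{eq:estimate}
\psi(v_j)\in J_{wp^{j+1}}\qquad\text{for all }j\ge0\,.
\end{equation}
The element $e=q'(0)$ is congruent to $-x^{p-1}$ modulo $J_1$, so it is a unit. Hence $q/e$ is a strict isomorphism from $F$ to the law $e^{-1}F'(eX,eY)$, whose classifying map sends $z\in MU_{2d}$ to $e^d\psi(z)$. Let $\epsilon$ be the canonical strict isomorphism from this law to its $p$-typification $F''$. The classifying map of $F''$ sends $v_j$ to $e^{p^j-1}\psi(v_j)$, so $F''$ has level $pw$ by~\eqref{eq:estimate}.

It remains to find the points. The coefficient of $X^i$ in $q$ comes from $\Lambda_{2(i-p)}$. For $d>0$, the coefficient of $X^{d+1}$ in $\epsilon$ is a unit times an element coming from $\Lambda_{2pd}$. By~\eqref{eq:degree}, the coefficients of both series tend to zero, and $\epsilon$ is the identity modulo $J_1$. So $\theta=\epsilon\circ(q/e)$ can be evaluated on $x_2,\dots,x_r$, and the values are killed by $[p]_{F''}$. Modulo $J_1$ we have
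\[
\theta(X)\equiv X-x^{1-p}X^p=-x^{1-p}\prod_{i\in\bF_p}(X+ix)\,,
\]
which is additive in $X$. Hence $\theta(x_2),\dots,\theta(x_r)$ are independent.
\end{proof}

\section{Geometric fixed points}

Let $R=\BP{n}$ and $V=(C_p)^r\subset\bT^r$, where $1\le r\le n$, and put $m=n-r$. We have $\pi_*(R^{h\bT^r})=R_*[[t_1,\dots,t_r]]$. Let $\chi$ be the product of the Euler classes
\[
[a_1](t_1)+_F\dots+_F[a_r](t_r)\,,\qquad 0\ne(a_1,\dots,a_r)\in\{0,\dots,p-1\}^r\,,
\]
of the corresponding characters. Since $R$ is complex oriented, $\Phi^VR\simeq R^{hV}[\chi^{-1}]$. Let $E$ be the completion of this $MU$-module at $(v_0,\dots,v_n)$, and put
\[
\kappa=\bF_p[t_1,\dots,t_r][\chi^{-1}]\,.
\]
In $\kappa$, the element $\chi$ is the product of the non-zero linear forms in the $t_l$.

\begin{lemma}\label{lem:homotopy}
The ring $E_*$ is concentrated in even degrees and is complete at the ideal $I=(v_0,\dots,v_n)E_*$, with $E_*/I=\kappa$. Each of $v_0,\dots,v_m$ and $v_r,\dots,v_n$ is a regular sequence that generates $I$.
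\end{lemma}

\begin{proof}
Let $D$ be the completion of $R^{h\bT^r}[\chi^{-1}]$ at $\mathfrak n=(v_0,\dots,v_n)$. Then $D_*$ is even and $\mathfrak n$-complete, with associated graded ring $\kappa[v_0,\dots,v_n]$. It follows that any $n+1$ homogeneous elements giving a $\kappa$-basis of $\mathfrak n/\mathfrak n^2$ form a regular sequence that generates $\mathfrak n$.

The map $BV\to B\bT^r$ is an iterated circle bundle with Euler classes $[p](t_l)$. The Gysin sequences therefore give $E\simeq D/([p](t_1),\dots,[p](t_r))$. Moreover,
\[
[p](t_l)\equiv\sum_{i=0}^nv_it_l^{p^i}\pmod{\mathfrak n^2}\,.
\]
Any $r$ consecutive columns of the matrix $(t_l^{p^i})$ have as determinant a power of the Moore determinant. This is a product of non-zero linear forms, and hence a unit in~$\kappa$. So the elements $[p](t_l)$, followed by either of the two sequences in the statement, give a basis of $\mathfrak n/\mathfrak n^2$.
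\end{proof}

\begin{lemma}\label{lem:coordinate}
The formal group law of $E_*$ is strictly isomorphic to a $p$-typical law whose coefficients $\bar v_j$ have the following properties. The sequence $\bar v_0,\dots,\bar v_m$ is regular and generates $I$. Each $\bar v_j$ lies in the ideal generated by the monomials in $\bar v_0,\dots,\bar v_m$ of weight at least $p^j$.
\end{lemma}

\begin{proof}
Let $J_u\subset E_*$ be the ideal generated by the monomials in $v_r,\dots,v_n$ of weight at least $u$. Then $J_{p^nu}\subset I^u\subset J_u$, so $E_*$ is complete for this filtration. Since $J_1=J_{p^r}=I$, the given law has level $1$, and $t_1,\dots,t_r$ are independent points. Applying Proposition~\ref{prop:quotient} $r$ times, we obtain a strictly isomorphic $p$-typical law with
\[
\bar v_j\in J_{p^{r+j}}\qquad\text{for all }j\ge0\,.
\]
The ideal $(v_0,\dots,v_m)=I$ is invariant under strict isomorphisms, so it is generated by $\bar v_0,\dots,\bar v_m$. These elements then give a basis of $I/I^2$, and so they form a regular sequence.

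Let $\bar J_u$ be the ideal generated by the monomials in $\bar v_0,\dots,\bar v_m$ whose weight is at least $u/p^r$. Then $\bar J_u\subset J_u$, and it remains to prove equality. For $0\le i\le m$ write
\[
\bar v_i=\sum_{i'\ge i}c_{ii'}\,v_{r+i'}+g_i\,,
\]
where $g_i$ is a linear combination of monomials in $v_r,\dots,v_{r+i-1}$ of weight at least $p^{r+i}$. In particular $g_i\in I^2$. The triangular matrix $(c_{ii'})$ thus relates two bases of $I/I^2$, so each $c_{ii}$ is a unit. By induction on $i$ we find that $v_{r+i}\in\bar J_{p^{r+i}}+J_{p^{r+i}+1}$. Taking products, $J_u\subset\bar J_u+J_{u+1}$ for every $u$. Since $J_{p^nu}\subset I^u\subset\bar J_u$, it follows that $J_u=\bar J_u$.
\end{proof}

\begin{proposition}\label{prop:admissible}
The spectrum $E$ admits an $m$-admissible $MU$-ring spectrum structure for which $E\simeq\widehat E$.
\end{proposition}

\begin{proof}
Let $A$ be the completion of $MU^{h\bT^r}[\chi^{-1}]$ at $(v_0,\dots,v_n)$. This is an $\mathbb E_\infty$-ring with even homotopy groups. Homotopy fixed points, localisation and completion are lax symmetric monoidal. So the $MU$-ring structure on $R$ makes $E$ an $A$-module with a unital product over $A$. By the description in the proof of Lemma~\ref{lem:homotopy}, the map $A_*\to E_*$ is surjective.

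Lift the coefficients of the strict isomorphism of Lemma~\ref{lem:coordinate} to $A_*$. The resulting power series defines a new complex orientation of $A$. By a theorem of Chadwick and Mandell~\cite[Theorem~1.2]{CM15}, every complex orientation of an $\mathbb E_2$-ring with even homotopy groups is realised by an $\mathbb E_2$-map from $MU$. Restriction of scalars along an $\mathbb E_2$-map is lax monoidal, so $E$ acquires a new $MU$-ring spectrum structure. Its unit sends $y_i$ to $0$ and $v_j$ to $\bar v_j$, so it is $m$-admissible by Lemma~\ref{lem:coordinate}. Finally, $E\to\widehat E$ is an isomorphism on homotopy groups, since $E_*$ is complete at the regular sequence $\bar v_0,\dots,\bar v_m$.
\end{proof}

\begin{theorem}\label{thm:rank}
Let $V$ be an elementary abelian $p$-group of rank $r$, with $1\le r\le n$. Then $\Phi^V\BP{n}$ has the same $H$-localisation as
\[
\bigvee_b\Sigma^{|b|}\BP{n-r}\,,
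\]
where $b$ ranges over a homogeneous basis of $\bF_p[t_1,\dots,t_r][\chi^{-1}]$.
\end{theorem}

\begin{proof}
The completion map $\Phi^VR\to E$ is an $H$-equivalence, as in Section~3.1. Now apply Theorem~\ref{thm:splitting} to the structure provided by Proposition~\ref{prop:admissible}.
\end{proof}

\section{Summary: The cyclic group}\label{sec:summary}

For $r=1$ no localisation is needed. At odd primes the conjecture of~\cite{DJKMW86} is stated for the symmetric group, so we include that form as well.

\begin{theorem}\label{thm:cyclic}
For every prime $p$ and every $n\ge1$ there are equivalences of spectra
\[
\BP{n}^{tC_p}\simeq\prod_{i\in\bZ}\Sigma^{2i}\BP{n-1}^\wedge_p
\]
and
\[
\BP{n}^{t\Sigma_p}\simeq\prod_{i\in\bZ}\Sigma^{2(p-1)i}\BP{n-1}^\wedge_p\,.
\]
\end{theorem}

\begin{proof}
Let $r=1$, so that $\Phi^VR=R^{tC_p}$ and $\kappa=\bF_p[t^{\pm1}]$. Both $R^{tC_p}$ and $E$ have even homotopy groups on which $t$ acts invertibly. With $u_i=v_it^{p^i-1}$, the completion map is given on $\pi_0$ by
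\[
\bZ_{(p)}[[u_1,\dots,u_n]]/(\langle p\rangle(t))\longto\bZ_p[[u_1,\dots,u_n]]/(\langle p\rangle(t))\,.
\]
Both rings are complete at $(u_1,\dots,u_n)$, and $\langle p\rangle(t)$ is congruent to $p$ modulo this ideal. So the map is an isomorphism, and $R^{tC_p}\simeq E$.

By Proposition~\ref{prop:admissible} and Theorem~\ref{thm:splitting}, we have $E\simeq\widehat W$, where $W=\bigvee_i\Sigma^{2i}B$ and $B=\BP{n-1}$. The $MU$-module $\prod_i\Sigma^{2i}B^\wedge_p$ is complete at $(v_0,\dots,v_{n-1})$, since each factor is. Modulo this sequence, the map $W\to\prod_i\Sigma^{2i}B^\wedge_p$ becomes the equivalence $\bigvee_i\Sigma^{2i}H\to\prod_i\Sigma^{2i}H$. Hence the product is $\widehat W$, which proves the first claim.

The $p$-local spectrum $R^{t\Sigma_p}$ is the summand of $R^{tC_p}$ on which $\bF_p^\times$ acts trivially. Since the formal group law is $p$-typical, this group acts on $t$ through the Teichm\"uller character. The summand therefore carries exactly the homotopy groups in degrees divisible by $2(p-1)$. The same is true of the factor $\prod_i\Sigma^{2(p-1)i}B^\wedge_p$ of the product. So the composite from this factor to $R^{t\Sigma_p}$ is an equivalence.
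\end{proof}

\backmatter

\end{document}
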